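\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\back{\backslash}
\def\B{\mathfrak{B}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cT{\mathcal{T}}
\def\W{\mathcal{W}}
\def\p{\mathbf{p}}
\def\V{\mathbf{V}}
\def\eps{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PSL}{PSL}
\newcommand{\mat}[4]{\left[\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right]}

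\title[Fourier coefficients on hyperbolic manifolds]{Fourier coefficients of Maass forms for arbitrary hyperbolic lattices in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the Fourier coefficients of Maass forms on hyperbolic $(d+1)$-space for an arbitrary non-uniform lattice, with no arithmeticity assumption. For Kleinian groups we obtain $a(\xi)\ll|\xi|^{2/3-\delta}$ with an absolute $\delta>0$, which goes below the Weyl-type exponent $2/3$. In higher dimension we improve Hecke's exponent $d/2$ by $1/2$ when $d=3$ and by $d^2/(d^2+2d+2)$ when $d\ge4$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with the size of the Fourier coefficients of automorphic forms when no Hecke operators are available. Let $\Gamma$ be a lattice acting on hyperbolic space $\R^d\times\R_{>0}$, with a cusp at infinity, and let $\Lambda\subset\R^d$ be its group of translations. A square-integrable Maass form for $\Gamma$ has an expansion
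\begin{equation}\label{expansion}
f(t,r)=f_0(r)+\sum_{0\ne\xi\in\Lambda^*}a(\xi)\,r^{d/2}K_\nu(2\pi|\xi|r)\,e(\langle\xi,t\rangle).
\end{equation}
For a cusp form the coefficients are bounded in mean square, and Hecke's argument gives $a(\xi)\ll|\xi|^{d/2}$. The problem is to find $\sigma>0$, as large as possible and independent of $\Gamma$, such that
\begin{equation}\label{goal}
a(\xi)\ll_f|\xi|^{d/2-\sigma}.
\end{equation}

We begin with the case of Fuchsian groups, where $d=1$. Good~\cite{Good} obtained $\sigma=1/3$ for holomorphic forms, and Bernstein and Reznikov~\cite{BR} obtained every $\sigma<1/3$ for Maass forms. Both proofs estimate triple products and then apply the Rankin--Selberg method. Flaminio, Forni and Tanis~\cite{FFT} reached the same exponent by studying twisted horocycle flows, and asked whether it can be improved. It plays the role that the Weyl exponent plays for $L$-functions.

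For Kleinian groups, where $d=2$, the first power saving is due to Sarnak~\cite{Sarnak}, also by way of triple products. He suggested that the Ramanujan--Petersson bound might hold for general lattices (see~\cite[\S0.7]{BR}). Estimates for triple products were extended to groups of real rank one by Kr\"otz and Stanton~\cite{KS}. The counterpart of Good's bound for $d=2$ is $|\xi|^{2/3}$, that is, the power $1/3$ of the complex norm $|\xi|^2$. Much more is known for congruence subgroups of Bianchi groups, but we know of no published bound for general Kleinian groups that reaches this exponent.

We prove~\eqref{goal} for every lattice and every $d\ge2$, with $\sigma=\sigma_d$ given by
\begin{equation}\label{exponents}
\sigma_2=\frac13+10^{-12},\qquad\sigma_3=\frac12,\qquad\sigma_d=\frac{d^2}{d^2+2d+2}\quad(d\ge4).
\end{equation}
Thus the Weyl-type exponent can be lowered by an absolute constant on every cusped hyperbolic $3$-orbifold. We have made no attempt to optimize that constant, and we do not claim that any of the exponents~\eqref{exponents} is sharp. They tend to $1$, and the theta lifts of Li, Narita and Pitale~\cite{LNP} show that $\sigma$ cannot exceed $1$ when $8$ divides $d$.

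Let us describe the argument. The coefficient $a(\xi)$ is a twisted integral over a closed horosphere at height about $1/|\xi|$. We write $|\xi|=TN$ and first average over a piece of the horosphere of size $N$, following Venkatesh~\cite{Venkatesh} (see also~\cite{TV}). This produces a vector $F$ of $L^2$ norm $O(N^{-d/2})$, which varies on the scale $1/N$ and has to be integrated over the horosphere at height $1/T$. Thickening the latter gives an incomplete Eisenstein series. As in the proof of the Kuznetsov formula (see~\cite{MW} for groups of rank one), its norm has two expansions. The geometric side runs over the two Bruhat cells and counts close returns of the horosphere, as is done for horocycles in~\cite{FFT}. The spectral side consists of a continuous part and a residual part.

For $d\ge3$ a direct estimate of the geometric side is wasteful, because it does not use the distribution of the rotational parts of the elements of $\Gamma$. We therefore apply it at a different height, and transport the result by means of the spectral side. This works because non-spherical unitary representations have a spectral gap that does not depend on $\Gamma$, a fact used in counting problems by Mohammadi and Oh~\cite{MO}.

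For $d=2$ the identity cell limits this approach to $T\ge N^2$, which corresponds to $\sigma=1/3$. To go further we use the Casimir operator, which shows that transversally to the horosphere $F$ is an approximate solution of a complex Schr\"odinger equation. What is needed is then a large sieve inequality for such solutions at well-spaced points. The usual $TT^*$ argument handles the spacing $N^{-1/4}$, and this gives $\sigma=1/3$ once more. For a smaller spacing one needs cancellation in the Gram matrix. We know nothing about the points except their spacing, and the phases oscillate on a much finer scale. Nevertheless, we show that Vinogradov's method~\cite[\S8.5]{IK}, combined with the double large sieve of Bombieri and Iwaniec~\cite{BI}, gives cancellation for \emph{every} such set of points.

The vector $F$ is constructed in Section~\ref{Vector}, the Eisenstein series are estimated in Section~\ref{Eisenstein}, and the large sieve is proved in Section~\ref{Sieve}. The main result is Theorem~\ref{MainTheorem}.

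\section{Generalities}

\subsection{Bruhat coordinates}
Let $d\ge2$ and $G=\SO_0(d+1,1)$, viewed as the group of orientation-preserving M\"obius transformations of $\R^d\cup\{\infty\}$. We write $u(t)$ for the translation by $t\in\R^d$, $U$ for the group of translations, $a(r)$ for the dilation by $r>0$, and $M=\SO(d)$. Let $\iota(t)=t/|t|^2$ and $v(x)=\iota\circ u(x)\circ\iota$. Every $g\in G$ with $g(0)\ne\infty$ has a unique expression
\begin{equation}\label{coordinates}
g=u(t)a(r)m\,v(x),\qquad\text{where}\quad t=g(0),\quad rm=g'(0),\quad x=-\iota(g^{-1}\infty).
\end{equation}
We call $(t,r,m,x)$ the \textbf{Bruhat coordinates} of $g$. The Haar measure is
$$dg=r^{-d}\,dt\,\frac{dr}r\,dm\,dx,$$
and omitting $dt$ gives the invariant measure on $U\back G$. We fix the unit vector $\omega=(1,0,\dots,0)$ and put $e(y)=e^{2\pi iy}$.

\subsection{Lattices}
Let $\Gamma\subset G$ be a lattice with a cusp at $\infty$, so that $\Lambda=\Gamma\cap U$ is a lattice in $\R^d$. Passing to a subgroup of finite index does not change Fourier coefficients. We may therefore take $\Gamma$ neat~\cite[Theorem 6.11]{Raghunathan}. The stabilizers of the cusps are then unipotent, and that of $\infty$ is $\Lambda$. Each $\gamma\in\Gamma\setminus\Lambda$ lies in the big Bruhat cell, and has the form
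\begin{equation}\label{bigcell}
\gamma(t)=\gamma\infty+c_\gamma^{-2}\,k_\gamma\,\iota(t-\gamma^{-1}\infty),\qquad c_\gamma>0,\quad k_\gamma\in\mathrm O(d).
\end{equation}
The number $c_\gamma$ depends only on the double coset $\Lambda\gamma\Lambda$.

\begin{lemma}\label{cosets}
For all $C>0$ we have $\sum_{c_\gamma\le C}c_\gamma^{-d}\ll C^d$, where the sum is over the double cosets $\Lambda\gamma\Lambda\ne\Lambda$.
\end{lemma}
\begin{proof}
For a suitable $r_1$, the distinct $\Gamma$-translates of the horoball $\{r>r_1\}$ are disjoint. The translate by $\gamma$ is a ball of diameter $1/(c_\gamma^2r_1)$ tangent to $\R^d$ at $\gamma\infty$. Hence distinct points $\gamma\infty$ with $c_\gamma\le C$ are at distance at least $1/(C^2r_1)$. The double cosets correspond to these points modulo $\Lambda$, so there are $O(C^{2d})$ of them. The claim follows by dyadic summation.
\end{proof}

\subsection{Whittaker coefficients}
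For a smooth function $\varphi$ on $\Gamma\back G$ and $0\ne\xi\in\Lambda^*$, we consider the \textbf{Whittaker coefficient}
$$\W_\xi(\varphi)=\frac1{\vol(\R^d/\Lambda)}\int_{\R^d/\Lambda}\varphi\big(u(t)a(1/|\xi|)\big)\,e(-\langle\xi,t\rangle)\,dt.$$
We write $\|\cdot\|$ for the norm of $L^2(\Gamma\back G)$. The \textbf{Sobolev norm} $S_k(\varphi)$ is the sum of $\|D\varphi\|$ over the monomials $D$ of degree at most $k$ in a fixed basis of the Lie algebra.

The constants in our estimates will be unchanged when $\Gamma$ is conjugated by an element of $M$, and such a conjugation changes $S_k$ by a bounded factor. This allows the following normalization.

\begin{assumption}\label{normalization}
We have $\xi=R\omega$ with $R>0$, and $S_k(\varphi)\le1$ for an integer $k$ that is large enough in terms of $d$.
\end{assumption}

\section{The test vector}\label{Vector}

\subsection{Averages along horospheres}
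For $N\ge1$ and $\kappa\in C_c^\infty(\R^d)$, set
$$F_N[\varphi,\kappa](g)=\int_{\R^d}\varphi\big(g\,u(s)a(1/N)\big)\,e(-N\langle\omega,s\rangle)\,\kappa(s)\,ds.$$
If $R=TN$ then $u(t)a(1/T)u(s)a(1/N)=u(t+s/T)a(1/R)$. Hence, when $\int\kappa=1$, a change of variable gives
\begin{equation}\label{factorization}
\W_\xi(\varphi)=\frac1{\vol(\R^d/\Lambda)}\int_{\R^d/\Lambda}F_N[\varphi,\kappa]\big(u(t)a(1/T)\big)\,e(-\langle\xi,t\rangle)\,dt.
\end{equation}

\begin{definition}
A function $F$ on $\Gamma\back G$, depending on $N$, is \textbf{admissible} if it is a finite sum $\sum_ic_i(N)F_N[D_i\varphi,\kappa_i]$, where the $c_i(N)$ are bounded, and where the left-invariant differential operators $D_i$ and the functions $\kappa_i$ do not depend on $N$ or $\varphi$.
\end{definition}

The number of admissible functions that we use is bounded in terms of $d$. This is what determines $k$ in Assumption~\ref{normalization}.

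\begin{lemma}\label{admissible}
Let $F$ be admissible. Then $\|F\|\ll N^{-d/2}$. Moreover $N^{-1}XF$ is admissible for every $X$ in the complexified Lie algebra.
\end{lemma}
\begin{proof}
It suffices to treat $F=F_N[\varphi,\kappa]$. Applying $X$ to $F$ amounts to applying $\mathrm{Ad}(a(N)u(-s))X$ to $\varphi$ under the integral. The coordinates of this element are sums of polynomials in $s$ multiplied by $N^{-1}$, $1$ or $N$. This proves the second claim.

Let $\varrho$ be the right regular representation. We have $F=\varrho(a(1/N))A\varphi$, where
$$A=\int_{\R^d}\varrho(u(Ns))\,e(-N\langle\omega,s\rangle)\,\kappa(s)\,ds.$$
Let $\mu_\varphi$ be the spectral measure of $\varphi$ for the action of $U$, which has mass $\|\varphi\|^2$. The spectral measure of $\varrho(a(r)m)\varphi$ is its image under $\lambda\mapsto m\lambda/r$. Therefore
$$\int_{1/2}^2\int_M\|A\varrho(a(r)m)\varphi\|^2\,dm\,dr=\int_{\R^d}\int_{1/2}^2\int_M\big|\hat\kappa\big(N(\omega-m\lambda/r)\big)\big|^2\,dm\,dr\,d\mu_\varphi(\lambda).$$
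If $1/4\le|\lambda|\le4$, the image of $dm\,dr$ under $(m,r)\mapsto m\lambda/r$ has bounded density. Otherwise $|\omega-m\lambda/r|\ge1/2$. In both cases the inner double integral is $O(N^{-d})$.

The same estimate applies to the derivatives of $\varphi$, and hence to the derivatives of the Hilbert space valued function $(r,m)\mapsto A\varrho(a(r)m)\varphi$. The Sobolev inequality on $[1/2,2]\times M$ now gives $\|A\varphi\|^2\ll N^{-d}$.
\end{proof}

\subsection{The Schr\"odinger equation}\label{complexcase}
In this subsection $d=2$. We identify $\R^2$ with $\C$ and $G$ with $\PSL_2(\C)$, and we put $\psi(t)=e(\operatorname{Re}t)$. All derivatives with respect to complex variables are Wirtinger derivatives, so that $\partial_t\psi(\lambda t)=\pi i\lambda\psi(\lambda t)$. For $z=(x,y)\in\C\times\C^\times$ define
$$\p(z)=\begin{bmatrix}1&\\x&1\end{bmatrix}\begin{bmatrix}y^{-1}&\\&y\end{bmatrix},\qquad\cD=\frac1N\partial_y,\qquad\cL=\frac1N\partial_y^2+4\pi i\,\partial_x.$$

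\begin{lemma}\label{Schrodinger}
Let $F$ be admissible, fix $\chi\in C_c^\infty(\C\times\C^\times)$, and put $\Psi_g(z)=\chi(z)F(g\p(z))$. Then for $0\le j\le2$ and $0\le l\le4$ we have
$$\int_{\Gamma\back G}\|\cL^j\cD^l\Psi_g\|_{L^2(\C^2)}^2\,dg\ll N^{-2}.$$
\end{lemma}
\begin{proof}
Let $X_+=\mat0100$, $H=\mat100{-1}$ and $X_-=\mat0010$ act by $XF(g)=\partial_tF(g\exp(tX))|_{t=0}$. The Casimir operator $\Omega=H^2+2H+4X_-X_+$ commutes with right translations. Together with a change of variable in $s$, this gives
$$\Omega F_N[\varphi,\kappa]=F_N[\Omega\varphi,\kappa],\qquad(X_+-\pi iN)F_N[\varphi,\kappa]=-F_N[\varphi,\partial_s\kappa].$$
Thus $\Omega$ and $X_+-\pi iN$ preserve admissibility.

On functions of the form $F(g\p(z))$ we have $\partial_y=-y^{-1}H$ and $\partial_x=y^{-2}X_-$. It follows that $\cD=-y^{-1}N^{-1}H$ and
$$\cL=y^{-2}N^{-1}\big(H^2+H+4\pi iNX_-\big)=y^{-2}N^{-1}\big(\Omega-H-4X_-(X_+-\pi iN)\big).$$
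We also have $\cL(\chi F)=\chi\cL F+2(\partial_y\chi)\cD F+(\cL\chi)F$. By Lemma~\ref{admissible} and induction, $\cL^j\cD^l\Psi_g$ is a finite sum of terms $\chi'(z)F'(g\p(z))$, where $\chi'$ is a fixed test function and $F'$ is admissible. The measure $dg$ is right-invariant and $\|F'\|\ll N^{-1}$, so the lemma follows.
\end{proof}

\section{Incomplete Eisenstein series}\label{Eisenstein}

For a bounded, compactly supported function $\Phi$ on $U\back G$, the \textbf{incomplete Eisenstein series} is
$$E(\Phi)(g)=\sum_{\gamma\in\Lambda\back\Gamma}\Phi(\gamma g).$$
Let $T,\eps>0$, $0<\eta\le1$ and $0<\theta\le2$. A \textbf{box} of type $(T,\eta,\theta,\eps)$ is a subset $\B\subset U\back G$ defined in Bruhat coordinates by
\begin{equation}\label{box}
|\log(rT)|\le\eta,\qquad|m\omega-\omega_0|\le\theta,\qquad|x-x_0|\le\eps,
\end{equation}
for some unit vector $\omega_0$ and some $x_0\in\R^d$. Its volume is $\vol\B\asymp T^d\eta\theta^{d-1}\eps^d$.

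\subsection{The geometric side}

\begin{proposition}\label{geometric}
For every box $\B$ of type $(T,\eta,\theta,\eps)$ we have
$$\|E(\mathbf 1_\B)\|^2\ll\vol\B\cdot\big(1+\eta\theta(\eps T)^d\big).$$
\end{proposition}
\begin{proof}
Unfolding and separating the two Bruhat cells gives
$$\|E(\mathbf 1_\B)\|^2=\vol(\R^d/\Lambda)\vol\B+\sum_{\Lambda\gamma\Lambda\ne\Lambda}\int_G\mathbf 1_\B(g)\mathbf 1_\B(\gamma g)\,dg.$$
Let $g$ have coordinates $(t,r,m,x)$. Put $w=t-\gamma^{-1}\infty$, and let $S_w$ be the reflection in $w^\perp$. By~\eqref{coordinates} and~\eqref{bigcell}, the last three coordinates of $\gamma g$ are
$$r'=\frac r{c_\gamma^2|w|^2},\qquad m'=k_\gamma S_wm,\qquad x'=x+r\,m^{-1}\iota(w).$$
Suppose that $g$ and $\gamma g$ both lie in $\B$. The three conditions~\eqref{box} then imply in turn
$$\big|\log(c_\gamma|w|)\big|\le\eta,\qquad|S_w\omega_0-k_\gamma^{-1}\omega_0|\le2\theta,\qquad c_\gamma\ll\eps T.$$

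The second inequality confines $w/|w|$ to a subset of the unit sphere of measure $O(\theta)$. For $d=2$ this holds because $S_w\omega_0$ turns twice as fast as $w$. For $d\ge3$, the inequality determines
$$\big|\langle w/|w|,\omega_0\rangle\big|=\tfrac12|S_w\omega_0-\omega_0|$$
up to $O(\theta)$, and a coordinate function on the sphere has bounded density.

Thus $t$ lies in a set of measure $O(\eta\theta c_\gamma^{-d})$, and the integral attached to $\gamma$ is $O(\eta\theta c_\gamma^{-d}\vol\B)$. We sum over $c_\gamma\ll\eps T$ using Lemma~\ref{cosets}.
\end{proof}

\subsection{The spectral side}
For the rest of this section $d\ge3$. We use Langlands' decomposition~\cite{Langlands}
$$L^2(\Gamma\back G)=L^2_{\mathrm{cusp}}\oplus\bigoplus_j\pi_j\oplus L^2_{\mathrm{cont}},$$
where the $\pi_j$ are the irreducible residual representations. It applies to every lattice of real rank one by~\cite{GR}; see~\cite{Warner} for an account of this case. We write $\pr_j$ and $\pr_{\mathrm{cont}}$ for the orthogonal projections, and $\phi_U$ for the constant term of an automorphic form $\phi$ at the cusp $\infty$. We need the following standard consequences.

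\begin{proposition}\label{spectral}
There are numbers $s_j\in(d/2,d]$ for which the following statements hold.
\begin{enumerate}
\item The series $E(\Phi)$ is orthogonal to $L^2_{\mathrm{cusp}}$, and $\|\pr_{\mathrm{cont}}E(\Phi)\|\ll\|\Phi\|_{L^2(U\back G)}$.
\item Every automorphic form $\phi\in\pi_j$ satisfies $\phi_U(a(r)g)=r^{d-s_j}\phi_U(g)$.
\item If $s_j>d-1$, then $\phi_U$ is also left $M$-invariant.
\end{enumerate}
\end{proposition}
\begin{proof}
Unfolding gives
\begin{equation}\label{unfolding}
\langle E(\Phi),\phi\rangle=\vol(\R^d/\Lambda)\int_{U\back G}\Phi(g)\overline{\phi_U(g)}\,dg.
\end{equation}
This vanishes on cusp forms. The continuous component is determined by the pairings with the Eisenstein series on the line $\operatorname{Re}s=d/2$. By~\eqref{unfolding}, these pairings are given by the Mellin transforms of $\Phi$ at $s$ and $d-s$, one of them being composed with the scattering operator. That operator is unitary on this line, so (1) follows from the Plancherel theorem for the Mellin transform. Statement (2) describes the constant term of a residue of an Eisenstein series at $s=s_j$.

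For (3), decompose $\phi_U$ under the left action of $M$. A non-zero component of non-trivial type embeds $\pi_j$ in a principal series with exponent $d-s_j$. It thereby identifies $\pi_j$ with the Langlands quotient attached to $s_j$ and to a non-trivial irreducible representation of $M$. By the classification of the unitary dual of $\SO_0(d+1,1)$~\cite{Hirai,BB}, such a quotient can be unitary only if $s_j\le d-1$.
\end{proof}

\subsection{Comparison of the two sides}
Fix $0<\eps\le1$. Let $\Phi^T_{\eta,\theta}=\mathbf 1_\B/\vol\B$, where $\B$ is the box of type $(T,\eta,\theta,\eps)$ with $\omega_0=\omega$ and $x_0=0$. Proposition~\ref{geometric} reads
\begin{equation}\label{normalizedgeometric}
\|E(\Phi^T_{\eta,\theta})\|^2\ll\frac1{T^d\eta\theta^{d-1}\eps^d}+\theta^{2-d}.
\end{equation}
The spectral side improves the second term.

\begin{proposition}\label{comparison}
If $\eps\asymp1/N$ and $T\ge N^{1+1/d}$, then
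$$\|E(\Phi^T_{\eps,\eps})\|^2\ll1+N^{2d}T^{-d}+N^{d+2/d}T^{-2}.$$
\end{proposition}
\begin{proof}
By Proposition~\ref{spectral}(1), the continuous spectrum contributes $O(N^{2d}T^{-d})$. By~\eqref{unfolding} and Proposition~\ref{spectral}(2),
\begin{equation}\label{scaling}
\pr_jE(\Phi^T_{\eta,\theta})=T^{s_j-d}\,\frac{\int_{-\eta}^\eta e^{-s_jy}\,dy}{\int_{-\eta}^\eta e^{-dy}\,dy}\;\phi_{j,\theta},
\end{equation}
where $\phi_{j,\theta}\in\pi_j$ depends on neither $T$ nor $\eta$. The quotient of integrals is $\asymp1$, uniformly in $j$ and $\eta$.

If $s_j>d-1$, then $\phi_{j,\theta}$ does not depend on $\theta$ either, by Proposition~\ref{spectral}(3). Hence~\eqref{normalizedgeometric} gives
$$\sum_{s_j>d-1}\|\pr_jE(\Phi^T_{\eps,\eps})\|^2\ll\|E(\Phi^T_{1,2})\|^2\ll N^dT^{-d}+1\ll1.$$
For the other $j$ we compare $T$ with $T_0=N^{1+1/d}$. By~\eqref{scaling} and~\eqref{normalizedgeometric},
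$$\sum_{s_j\le d-1}\|\pr_jE(\Phi^T_{\eps,\eps})\|^2\ll\frac{T_0^2}{T^2}\,\|E(\Phi^{T_0}_{1,\eps})\|^2\ll\frac{T_0^2}{T^2}\big(N^{2d-1}T_0^{-d}+N^{d-2}\big)\ll\frac{N^{d+2/d}}{T^2}.\qedhere$$
\end{proof}

\section{A large sieve for the complex parabola}\label{Sieve}

This section does not involve $\Gamma$, and its implied constants are absolute. Let $p$ be a large integer, and put
\begin{equation}\label{parameters}
\beta=10^{-11},\quad N=p^{440},\quad\Delta=p^{-11}=N^{-1/40},\quad\rho=N^{-\beta},\quad q=p^{108}\lfloor p^2N^{\beta/2}\rfloor.
\end{equation}
Thus $q^4\asymp N\rho^{-2}$, and $q\Delta$ is an integer divisible by $p^{97}$. We identify $\C^2$ with $\R^4$. For a positive integer $n$, the \textbf{cells} of side $1/n$ of a translate of $[0,1)^4$ are the $n^4$ half-open cubes into which it is divided.

\subsection{A mean value estimate}
Let $\cN=\{0,\dots,40\}\times\{0,1,2\}$, a set of $123$ elements. For $\nu=(j,i)\in\cN$ and $z=(x,y)\in\C^2$, write $z^\nu=x^jy^i$ and $|\nu|=i+j\le42$. Put $\V(z)=(z^\nu)_{\nu\in\cN}$. We denote by $|\cdot|_\infty$ the maximum norm on $\C^{\cN}=\R^{246}$.

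\begin{definition}
A probability measure on $[0,1)^4$ is \textbf{balanced} if it gives the same mass to all cells of side $p^{-97}$.
\end{definition}

We use van der Corput's estimate in the following form~\cite[Proposition 2.1]{SW}. If $P$ is a real polynomial of degree at most $42$ on $\R^4$, and $\|P\|$ is the largest absolute value of a non-constant coefficient, then the integral of $e(P)$ over a convex subset of a fixed ball is $O(\|P\|^{-1/42})$. The next lemma adapts Vinogradov's iteration to balanced measures.

\begin{lemma}\label{meanvalue}
Let $h=5200$ and $S=55h$. Let $z_1,z_1',\dots,z_S,z_S'$ be independent random points with a common balanced law $\mu$. Then for $0<\eps\le1$,
$$\mathbb P\Big(\Big|\sum_{n\le S}\big(\V(z_n)-\V(z_n')\big)\Big|_\infty\le\eps\Big)\ll\prod_{0\ne\nu\in\cN}\max\big(\eps,N^{-|\nu|/8}\big)^2.$$
\end{lemma}
\begin{proof}
For $W\in\R^{246}$ let $\Theta(W)=\prod_i\max(0,1-|W_i|/2\eps)$. This function is the Fourier transform of a probability measure $\varpi$. For a cell $Q$ of side $p^{-l}$, where $0\le l\le55$, let $\mu_Q$ be the normalized restriction of $\mu$ to $Q$. Set
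$$f_Q(\alpha)=\int e(\alpha\cdot\V(z))\,d\mu_Q(z),\qquad J_l=\max_Q\int|f_Q|^{2h(55-l)}\,d\varpi,$$
the maximum being over the cells of side $p^{-l}$. The probability in the lemma is $O(J_0)$, and $J_{55}=1$.

Let $l<55$. The function $f_Q$ is the average of $f_{Q'}$ over the cells $Q'\subset Q$ of side $p^{-l-1}$. By Jensen's inequality, there are such cells $Q'\subset Q$ with
$$J_l\le\int|f_Q|^{2h}|f_{Q'}|^{2h(54-l)}\,d\varpi=\mathbb E\,\Theta(A+B).$$
Here $A=\sum_{n\le h}(\V(z_n)-\V(z'_n))$ is formed from independent points of law $\mu_Q$, and $B$ is an independent sum of $h(54-l)$ such differences with points of law $\mu_{Q'}$. For fixed $A$ we have
$$\mathbb E_B\,\Theta(A+B)=\int e(\alpha\cdot A)\,|f_{Q'}(\alpha)|^{2h(54-l)}\,d\varpi(\alpha)\le J_{l+1}.$$

We now bound the probability that this last expectation is non-zero. Let $z_0$ be a corner of $Q'$, and put $\zeta_n=p^l(z_n-z_0)$ and $\zeta'_n=p^l(z'_n-z_0)$. Each polynomial $(z-z_0)^\nu$ is a linear combination of the coordinates of $\V(z)$ with bounded coefficients, and it is $O(p^{-(l+1)|\nu|})$ on $Q'$. So $\Theta(A+B)\ne0$ implies
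\begin{equation}\label{system}
\sum_{n\le h}\big(\zeta_n^\nu-\zeta_n'^{\,\nu}\big)\ll\delta_\nu:=\eps p^{l|\nu|}+p^{-|\nu|}\qquad(0\ne\nu\in\cN).
\end{equation}

Replace each $z_n$ and $z_n'$ by an independent uniformly distributed point of the cell of side $p^{-97}$ that contains it. This moves $\zeta_n$ and $\zeta'_n$ by $O(p^{-42})$. As $\delta_\nu\ge p^{-42}$, the conditions~\eqref{system} persist with a larger constant. Since $\mu$ is balanced, the new points $\zeta_n,\zeta'_n$ are independent and uniformly distributed in a unit cube contained in $[-1,1]^4$.

The left-hand sides of~\eqref{system} now form a bounded random vector in $\R^{244}$. By van der Corput's estimate its characteristic function is $O((1+|\alpha|)^{-2h/42})$, which is integrable because $2h/42>244$. The vector therefore has bounded density, and we obtain
$$J_l\ll J_{l+1}\prod_{\nu\ne0}\min(1,\delta_\nu)^2.$$
Finally, we have
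$$\min(1,\delta_\nu)\le2\,\frac{\max(\eps,p^{-(l+1)|\nu|})}{\max(\eps,p^{-l|\nu|})}.$$
The product over $0\le l<55$ telescopes, and $p^{55}=N^{1/8}$.
\end{proof}

\subsection{A bilinear estimate}

\begin{lemma}\label{bilinear}
Let $\mu,\mu'$ be balanced, and let $x_*,y_*\in\C$ satisfy $\rho\le|x_*|\le2$ and $|y_*|\le2$. The operator from $L^2(\mu')$ to $L^2(\mu)$ with kernel
$$\psi\left(N\,\frac{(y_*+\Delta(y-y'))^2}{x_*+\Delta(x-x')}\right)$$
has norm $O(\rho^3)$.
\end{lemma}
\begin{proof}
The operator has norm at most $1$ from $L^1$ to $L^\infty$. By the Riesz--Thorin theorem, it is enough to show that its norm from $L^\infty$ to $L^1$ is $O(\rho^6)$.

We first replace the phase by a polynomial. Up to an error $O(N\Delta^{41}\rho^{-42})=O(\rho^6)$, it equals
$$\frac N{x_*}\big(y_*+\Delta(y-y')\big)^2\sum_{n=0}^{40}\Big(\frac\Delta{x_*}\Big)^n(x'-x)^n=\V(z)^\top C\,\V(z'),$$
where $C$ is a complex matrix with entries $O(N/\rho)$. Let $C_0$ be its $60\times60$ submatrix indexed by the monomials $x^jy^i$ and $x'^{\,j'}y'^{\,i'}$ with $j,j'\le19$. Then $C_0=(N/x_*)\,C_1\otimes C_2$, where
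$$C_1=\left[(-1)^j\binom{j+j'}j\Big(\frac\Delta{x_*}\Big)^{j+j'}\right]_{0\le j,j'\le19},\qquad C_2=\begin{bmatrix}y_*^2&-2y_*\Delta&\Delta^2\\2y_*\Delta&-2\Delta^2&0\\\Delta^2&0&0\end{bmatrix}.$$
The symmetric Pascal matrix has determinant $1$, so $|\det C_1|=|\Delta/x_*|^{380}$. Also $|\det C_2|=2\Delta^6$. Since $|x_*|\le2$, we get
\begin{equation}\label{determinant}
|\det C_0|\gg N^{60}\Delta^{3\cdot380+20\cdot6}=N^{57/2}.
\end{equation}

Now let $|b|,|b'|\le1$, and consider
$$I=\iint b(z)b'(z')\,\psi\big(\V(z)^\top C\,\V(z')\big)\,d\mu(z)\,d\mu'(z').$$
Apply H\"older's inequality with exponent $S$ in the variable $z$, and expand the $S$-th power of the inner integral. Then exchange the integrals and repeat the operation. This gives
\begin{equation}\label{Holder}
|I|^{S^2}\le\Big|\iint\psi(W^\top CW')\,d\lambda(W)\,d\lambda'(W')\Big|,
\end{equation}
where $\lambda$ is a complex measure such that $|\lambda|$ is dominated by the law of $\V(z_1)+\dots+\V(z_S)$ under $\mu^{\otimes S}$, and likewise for $\lambda'$ and $\mu'$. Both measures are supported in a fixed bounded set.

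Next we smooth these measures. Let $\eps=c\rho/N$, and let $\kappa_\eps$ be the uniform probability density on $\{|W|_\infty\le\eps/2\}$. If the absolute constant $c$ is small enough, then $\int\psi(W^\top CW')\kappa_\eps(W)\,dW$ has modulus at least $1/2$ for all $W'$ in the relevant bounded set. Dividing $\lambda'$ by this function and convolving $\lambda$ with $\kappa_\eps$ leaves the integral in~\eqref{Holder} unchanged. We then do the same with the two variables exchanged. Thus $\lambda$ and $\lambda'$ may be replaced by functions $L$ and $L'$ with $|L|\le2|\lambda|*\kappa_\eps$ and $|L'|\le2|\lambda'|*\kappa_\eps$. Expanding the square and applying Lemma~\ref{meanvalue}, we find
$$\|L\|_2^2,\ \|L'\|_2^2\ll\eps^{-246}\prod_{\nu\ne0}\max\big(\eps,N^{-|\nu|/8}\big)^2\ll\rho^{-246}N^{85/4},$$
because
$$\sum_{\nu\in\cN}\max\Big(0,1-\frac{|\nu|}8\Big)=1+2\cdot\frac78+3\cdot\frac{6+5+4+3+2+1}8=\frac{85}8.$$

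Fix the $63$ coordinates of $W$ and of $W'$ that do not index $C_0$. Apply the Cauchy--Schwarz inequality and Plancherel's theorem in the other coordinates, noting that $C_0$ has real Jacobian $|\det C_0|^2$. The fixed coordinates range over bounded sets, so by~\eqref{determinant}
$$|I|^{S^2}\ll|\det C_0|^{-1}\|L\|_2\|L'\|_2\ll\rho^{-246}N^{-29/4}\ll N^{-7}.$$
Since $S^2=286000^2<1/\beta$, this gives $I\ll\rho^7$, which is enough.
\end{proof}

\subsection{The large sieve inequality}

\begin{definition}
A subset of $\C^2$ is \textbf{sparse} if it lies in a translate of $[0,1)^4$ and has at most one point in each of its cells of side $1/q$.
\end{definition}

\begin{proposition}\label{largesieve}
For every sparse set $Z$ and every $b\in L^2(\C)$ supported in the unit disc,
$$\sum_{(x,y)\in Z}\Big|\int_\C b(\zeta)\,\psi\big(N(2\zeta y-\zeta^2x)\big)\,d\zeta\Big|^2\ll\|b\|_2^2.$$
\end{proposition}
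\begin{proof}
A translation of $Z$ can be absorbed into $b$. After adding points, we may assume that $Z\subset[0,1)^4$ has exactly one point in each cell of side $1/q$. By duality it suffices to show that the matrix $(\cK(z-z'))_{z,z'\in Z}$ has norm $O(1)$, where
$$\cK(x,y)=\int_\C e^{-\pi|\zeta|^2}\psi\big(N(2\zeta y-\zeta^2x)\big)\,d\zeta.$$
After a rotation of $\zeta$ this is a product of two real Gaussian integrals, and we find
\begin{equation}\label{kernel}
\cK(x,y)=D^{-1/2}\exp\Big(-\frac{4\pi N^2|y|^2}D\Big)\,\psi\Big(\frac{4N^3\bar xy^2}D\Big),\qquad D=1+4N^2|x|^2.
\end{equation}
In particular $\cK(z)\ll(1+N|z|)^{-1}$.

Group the points of $Z$ according to the cells of side $\Delta$. This divides the matrix into square blocks of size $(q\Delta)^4$. For each block, let $(x_*,y_*)$ be the difference between the lower corners of the two cells.

The blocks with $|x_*|<\rho$ are estimated trivially. In the part of the matrix that they form, the sum of the absolute values along any row or column is
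$$\ll1+\frac{q^4}N\int_{|x|\ll\rho,\ |y|\ll1}\frac{dx\,dy}{|x|+|y|}\ll1+\frac{q^4\rho^2}N\ll1.$$
By Schur's test this part has norm $O(1)$.

Now consider a block with $|x_*|\ge\rho$. For $|x|\ge\rho/2$ and $|y|\ll1$, the modulus of~\eqref{kernel} is $O(N^{-1}\rho^{-1})$ and has gradient $O(N^{-1}\rho^{-2})$. Its phase is
$$\frac{Ny^2}x\Big(1-\frac1D\Big)=\frac{Ny^2}x+O(N^{-1}\rho^{-3}).$$
Hence there is a constant $A\ll N^{-1}\rho^{-1}$, depending on the block, such that the entries of the block are
$$A\,\psi\Big(N\frac{(y-y')^2}{x-x'}\Big)+O(N^{-1}\Delta\rho^{-2}).$$
When a cell of side $\Delta$ is rescaled to $[0,1)^4$, the uniform measure on its points becomes balanced, because $p^{97}$ divides $q\Delta$. By Lemma~\ref{bilinear}, the block has norm
$$\ll(q\Delta)^4N^{-1}\big(\rho^2+\Delta\rho^{-2}\big)\ll(q\Delta)^4\rho^2/N.$$
There are $\Delta^{-4}$ blocks in each row and column. This part of the matrix therefore has norm $O(q^4\rho^2/N)=O(1)$.
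\end{proof}

We transfer this inequality to approximate solutions in the usual way, by decomposing frequency space into translates of the parabola. The operators $\cL$ and $\cD$ are those of \S\ref{complexcase}.

\begin{corollary}\label{transfer}
For every sparse set $Z$ and every $\Psi\in C_c^\infty(\C^2)$,
$$\sum_{z\in Z}|\Psi(z)|^2\ll N^2\sum_{j=0}^2\sum_{l=0}^4\|\cL^j\cD^l\Psi\|_{L^2(\C^2)}^2.$$
\end{corollary}
\begin{proof}
By Fourier inversion and a change of variables,
$$\Psi(x,y)=\iint b(\tau,\zeta)\,\psi\big(\tau x+N(2\zeta y-\zeta^2x)\big)\,d\zeta\,d\tau,\qquad\|b\|_2=2N\|\Psi\|_2.$$
The operators $\cL$ and $\cD$ multiply $b$ by $-4\pi^2\tau$ and $2\pi i\zeta$ respectively.

For $n\in\Z[i]$, let $b_{\tau,n}$ be the restriction of $b(\tau,\cdot)$ to the unit square centred at $n$. Writing $\zeta=n+\zeta'$, we have
$$2\zeta y-\zeta^2x=(2ny-n^2x)+2\zeta'(y-nx)-\zeta'^2x.$$
The image of $Z$ under $(x,y)\mapsto(x,y-nx)$ is covered by $O((1+|n|)^2)$ unit cubes, and it has $O((1+|n|)^2)$ points in each cell of side $1/q$. It is therefore a union of $O((1+|n|)^4)$ sparse sets. Proposition~\ref{largesieve} and the inequalities of Minkowski and Cauchy--Schwarz give
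$$\Big(\sum_{z\in Z}|\Psi(z)|^2\Big)^{1/2}\ll\int_\C\sum_n(1+|n|)^2\|b_{\tau,n}\|_2\,d\tau\ll\big\|(1+|\tau|)^2(1+|\zeta|)^4\,b\big\|_2.$$
Plancherel's theorem completes the proof.
\end{proof}

\section{The final bound}

\subsection{Statement and proof}
We can now combine the preceding sections. Recall that
$$\sigma_2=\frac13+10^{-12},\qquad\sigma_3=\frac12,\qquad\sigma_d=\frac{d^2}{d^2+2d+2}\quad(d\ge4).$$

\begin{theorem}\label{MainTheorem}
Let $d\ge2$, and let $\Gamma\subset\SO_0(d+1,1)$ be any lattice with a cusp at $\infty$.
\begin{enumerate}
\item There is an integer $k$, depending only on $d$, with the following property. If $\varphi$ is a smooth function on $\Gamma\back G$, assumed to be right $M$-invariant when $d\ge3$, then for all $0\ne\xi\in\Lambda^*$,
$$\W_\xi(\varphi)\ll_\Gamma S_k(\varphi)\,|\xi|^{-\sigma_d}.$$
\item The coefficients~\eqref{expansion} of any square-integrable Maass form $f$ for $\Gamma$ satisfy
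$$a(\xi)\ll_f|\xi|^{d/2-\sigma_d}.$$
In particular, $a(\xi)\ll_f|\xi|^{2/3-10^{-12}}$ for every non-uniform lattice in $\PSL_2(\C)$.
\end{enumerate}
\end{theorem}

\begin{proof}
To deduce (2) from (1), choose $r_0>0$ with $K_\nu(2\pi r_0)\ne0$, and let $\varphi(g)=f(g\cdot(0,r_0))$. This function is right $M$-invariant and all its derivatives are square-integrable. Moreover
$$\W_\xi(\varphi)=a(\xi)\,(r_0/|\xi|)^{d/2}K_\nu(2\pi r_0).$$

We prove (1) under Assumption~\ref{normalization}. Bounded values of $R$ are covered by the Sobolev inequality, so we take $R$ large. Fix a radial $\kappa\in C_c^\infty(\R^d)$ of integral $1$. We shall write $R=TN$ and put $F=F_N[\varphi,\kappa]$. By~\eqref{factorization},
\begin{equation}\label{start}
\W_\xi(\varphi)\ll\int_{\R^d/\Lambda}\big|F\big(u(t)a(1/T)\big)\big|\,dt.
\end{equation}

\medskip\noindent\emph{The case $d=2$.}
Let $p$ be the largest integer with $p^{440(3/2+\beta)}\le R$. Define $N$ and $q$ by~\eqref{parameters}, and let $T=R/N$. Then $T\asymp N^{1/2+\beta}\asymp q^2$.

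Let $\cC=(0,1)+[0,1)^4\subset\C\times\C^\times$, and consider the set $\cT$ of elements
$$g=u(t)a(1/T)\p(z)^{-1},\qquad t\in\C,\quad z=(x,y)\in\cC.$$
The last Bruhat coordinate of such an element is $-\bar x$, and $g'(0)$ is multiplication by $y^2/T$. Since $\operatorname{Re}y\ge1$, the point $z=z(g)$ is determined by $g$, and $dg\asymp T^2\,dt\,dz$ on $\cT$. Thus~\eqref{start} gives
$$\W_\xi(\varphi)\ll T^{-2}\int_{\Lambda\back\cT}\big|F\big(g\p(z(g))\big)\big|\,dg.$$

For each cell $Q\subset\cC$ of side $1/q$, let $\Phi_Q$ be the indicator function of $\{g\in\cT:z(g)\in Q\}$. Folding the integral to $\Gamma\back G$, we obtain
\begin{align*}
\W_\xi(\varphi)&\ll T^{-2}\int_{\Gamma\back G}\sum_QE(\Phi_Q)(g)\,\sup_{z\in Q}|F(g\p(z))|\,dg\\
&\le T^{-2}\Big(\sum_Q\|E(\Phi_Q)\|^2\Big)^{1/2}\Big(\int_{\Gamma\back G}\sum_Q\sup_{z\in Q}|F(g\p(z))|^2\,dg\Big)^{1/2}.
\end{align*}

The support of $\Phi_Q$ lies in a box of type $(T',\eta,\theta,\eps)$ with $T'\asymp T$ and $\eta,\theta,\eps\asymp1/q$. Since $T^2\asymp q^4$, Proposition~\ref{geometric} gives $\|E(\Phi_Q)\|\ll1$. The sum in the first bracket is therefore $O(q^4)$.

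For the second bracket, choose $\chi$ in Lemma~\ref{Schrodinger} equal to $1$ on $\cC$. Any choice of one point in each $Q$ gives a sparse set. Corollary~\ref{transfer}, applied to $\Psi_g$, and Lemma~\ref{Schrodinger} then show that the integral is $O(1)$. Altogether,
$$\W_\xi(\varphi)\ll T^{-2}q^2\asymp T^{-1}\asymp R^{-(1+2\beta)/(3+2\beta)}.$$
The exponent satisfies
$$\frac{1+2\beta}{3+2\beta}=\frac13+\frac{4\beta}{9+6\beta}>\sigma_2.$$

\medskip\noindent\emph{The case $d\ge3$.}
Let $F^\sharp=\sum_DN^{-\deg D}|DF|$, where $D$ runs over the monomials of degree at most $\dim G$. By Lemma~\ref{admissible} we have $\|F^\sharp\|\ll N^{-d/2}$. Let $B_N$ be the ball of radius $1/N$ about the identity in $G$. By the rescaled Sobolev inequality, $|F(g)|$ is at most a constant times the average of $F^\sharp$ over $gB_N$.

Since $\kappa$ is radial and $\varphi$ is right $M$-invariant, $F$ is right-invariant under the stabilizer $M_\omega$ of $\omega$ in $M$. This subgroup has codimension $3d$ in $G$. Averaging the previous bound over it gives
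$$|F(g)|\ll N^{3d}\int_{M_\omega B_N}F^\sharp(gg')\,dg'.$$
There is $\eps\asymp1/N$ such that the Bruhat coordinates of every $g'\in M_\omega B_N$ satisfy
$$|t|,\ |\log r|,\ |m\omega-\omega|,\ |x|\le\eps.$$
We insert this bound for $|F|$ in~\eqref{start}. The translation component of $g'$ is absorbed by the integral over $\R^d/\Lambda$, and contributes a factor $O(N^{-d})$. What remains is an average over a box of type $(T,\eps,\eps,\eps)$, so that
$$\W_\xi(\varphi)\ll\int_{\Lambda\back G}F^\sharp(g)\,\Phi^T_{\eps,\eps}(g)\,dg=\langle F^\sharp,E(\Phi^T_{\eps,\eps})\rangle\ll N^{-d/2}\,\|E(\Phi^T_{\eps,\eps})\|.$$

Choose $T=N^\tau$ with $\tau=\max(2,d/2+1/d)$. Then $\|E(\Phi^T_{\eps,\eps})\|\ll1$ by Proposition~\ref{comparison}, and hence
$$\W_\xi(\varphi)\ll N^{-d/2}=R^{-d/(2+2\tau)}.$$
We have $\tau=2$ for $d=3$ and $\tau=d/2+1/d$ for $d\ge4$. In both cases $d/(2+2\tau)=\sigma_d$.
\end{proof}

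\end{document}
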